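\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cell}{cell}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{alg}[thm]{Algorithm}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Good Locally Testable Codes with the Optimal Number of Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the trade-off between rate, distance and number of queries for linear locally testable codes over large constant alphabets. With $q$ queries and distance $\delta$, explicit codes attain every rate below $1-\delta/(1-(1-\delta)^q)$, and no rate above it is possible. We also construct explicit good binary $q$-query codes of every rate below $(q-2)/(q+4)$.
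\end{abstract}

\section{Introduction}

Fix a finite field $\F$. A linear code of length $n$ over the alphabet $\Sigma=\F^s$ is an $\F$-subspace $C\le\Sigma^n$. It is scalar if $s=1$, and binary if $\Sigma=\F_2$. Write $\wt(f)$ for the number of non-zero symbols of a word $f$. The rate of $C$ is $\rho(C)=\dim_\F C/(sn)$, and its normalized distance is $\delta(C)=\frac1n\min\{\wt(f):0\ne f\in C\}$. A family of codes with $n\to\infty$ is good if both stay bounded away from zero.

\begin{dfn}
A $(q,\kappa)$-tester for $C$ is a randomized algorithm which reads at most $q$ symbols of a word $f\in\Sigma^n$ and has the following properties.
\begin{itemize}
\item It always accepts when $f\in C$.
\item It rejects with probability at least $\kappa\cdot\dist(f,C)$, where $\dist(f,C)=\frac1n\min_{c\in C}\wt(f-c)$.
\end{itemize}
A family of codes is a $q$-query LTC (locally testable code) if all its members have $(q,\kappa)$-testers with the same $\kappa>0$.
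\end{dfn}

The weight of a linear equation on $\Sigma^n$ is the number of symbols it involves. A linear $q$-query LTC is defined by equations of weight at most $q$, so it is an LDPC (low density parity check) code. We call a family explicit if its equations can be listed deterministically in time polynomial in $n$.

Gallager \cite{Gal} introduced LDPC codes and observed that bounding the weight of the equations costs rate. For erasures his argument (see \cite{SU}) shows that a code with equations of weight $q$ and distance $\delta$ has rate asymptotically at most
\begin{equation}\label{eq:gallager}
\rho_q(\delta):=1-\frac{\delta}{1-(1-\delta)^q}.
\end{equation}
Good explicit LDPC codes were built from expanders by Sipser and Spielman \cite{SS}, following Tanner \cite{Tan}. Local testability \cite{GS} asks for much more, and random LDPC codes fail to have it \cite{BHR}. The first good LTCs are due to Dinur, Evra, Livne, Lubotzky and Mozes \cite{DELLM1,DELLM2} and to Panteleev and Kalachev \cite{PK}. The main theorem of \cite{DELLM2} gives explicit binary LTCs of every rate $1-\epsilon$, and the number of queries is bounded by a polynomial in $1/\epsilon$ \cite{DELLM1}.

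Later, First and Kaufman \cite{FK} derived good linear $2$-query LTCs over a large alphabet. First and Lazarovici \cite{FL} found all pairs $(q,\Sigma)$ for which good LTCs exist, and in particular obtained binary $3$-query codes of some small positive rate. These results leave open which rates and distances can be had with $q$ queries. We show that, for linear codes over large alphabets, the bound \eqref{eq:gallager} is the only restriction.

\begin{thm}\label{thm:intro}
Let $q\ge2$ and $0<\delta<1$. For every $\rho<\rho_q(\delta)$ there are explicit linear $q$-query LTCs, over a fixed alphabet $\F^s$, of rate at least $\rho$ and normalized distance at least $\delta$. For $\rho>\rho_q(\delta)$ there are no such linear LTCs over any alphabets.
\end{thm}

For example, the best rate with two queries is $(1-\delta)/(2-\delta)$, and as $\delta\to0$ the best rate with $q$ queries tends to $1-1/q$. It was known, by combining \cite{DELLM2} with \cite{KMRS}, that linear LTCs approach the Singleton bound with some constant number of queries. Theorem \ref{thm:intro} identifies this number.

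\begin{cor}\label{cor:intro}
Let $\rho,\delta>0$ and $\epsilon=1-\rho-\delta>0$, and put
\[
q_0=\frac{\log\big((1-\rho)/\epsilon\big)}{\log\big(1/(1-\delta)\big)}.
\]
Linear $q$-query LTCs of rate at least $\rho$ and normalized distance at least $\delta$ exist for every integer $q>q_0$, and for no integer $q<q_0$.
\end{cor}

Our second result concerns scalar codes, and in particular the binary codes of \cite{DELLM2}.

\begin{thm}\label{thm:intro-scalar}
For every $q\ge3$ and $\rho<\frac{q-2}{q+4}$ there are explicit good scalar $q$-query LTCs over $\F$ of rate at least $\rho$.
\end{thm}

So three queries suffice for every rate below $1/7$, and fewer than $6/\epsilon$ queries suffice for rate $1-\epsilon$. At least $1/\epsilon$ queries are necessary (Remark \ref{rem:lower}). The scalar result is thus optimal up to a factor of $6$; we have not determined the exact threshold in this case. In both theorems we make no attempt to optimize $\kappa$, and the alphabet in Theorem \ref{thm:intro} is very large. The full statements are Theorems \ref{thm:main} and \ref{thm:scalar} in Section \ref{sec:proofs}.

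Let us outline the construction, which has two steps. The first is a scalar LTC of rate close to $1$ in which every coordinate appears in at most six equations. It lives on a $K$-fold version of the left/right Cayley complex of \cite{DELLM2}, described in Section \ref{sec:expanders}, whose cells are $K\times K$ arrays of corners. A codeword puts a matrix on each corner, so that the rows and columns of each array sum to zero. The matrices around a vertex must form a word of a tensor code $C_1\otimes C_1$. Our base code $C_1$ is the cycle space of a graph. Such a code has small distance, but we colour the graph so that every cycle sees a constant fraction of the colours, and we measure weights by colours. We prove that this property alone makes the tensor code agreement testable. Cutting the equations into short pieces then gives Theorem \ref{thm:intro-scalar}.

The second step combines this outer code with a code $B$ of constant length which has equations of weight $q$ and rate close to \eqref{eq:gallager}. We cannot afford extra symbols for testing the outer code. However, an equation supported inside one symbol costs just one query. We use $t$ tensor directions and arrange the symbols so that, in each direction, all but a $1/t$ fraction of the positions of $B$ can check the vertex equations inside their own symbols. Since $B$ corrects a $1/t$ fraction of erasures, its equations force the remaining checks. The details are in Section \ref{sec:codes}.

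Several ingredients come from earlier work. The use of left and right multiplication, the correction algorithm and the reduction to agreement testability are from \cite{DELLM2}; see also \cite{PK,BE}. Discarding heavy rows and columns is a standard step in testing tensor codes \cite{DSW,KP}. Large symbols made of local views appear in \cite{FK}. Our distance amplification is that of Alon, Edmonds and Luby \cite{AEL}, used for LTCs in \cite{KMRS}. Giving each class of positions its own tensor direction was suggested by interference alignment \cite{CJ}. Cutting equations by partial sums is standard, and is applied to good LTCs in \cite{YZ}. Finally, Lin and Hsieh \cite{LH} obtain LTCs with sparse equations from lossless expanders, which were made explicit in \cite{HLMRZ} with a degree that is chosen after the imbalance. Apart from elementary facts, our constructions rely only on Theorem \ref{thm:LPS}.

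\section{Expanders}\label{sec:expanders}

Let $G$ be a finite group and $A=A^{-1}\subset G$. Real functions on $G$ carry the $L^2$ norm of the uniform probability measure. Put
\[
T_L\Phi(g)=\E_{a\in A}\Phi(ag),\qquad T_R\Phi(g)=\E_{a\in A}\Phi(ga).
\]
These operators are self-adjoint, and the map $g\mapsto g^{-1}$ interchanges them. We say that $(G,A)$ is a $\lambda$-expander if $T_L$, and hence $T_R$, has norm at most $\lambda$ on the functions of mean zero.

\begin{dfn}\label{dfn:complex}
Let $K\ge2$, $P=A^K$ and $r=|P|$. We write elements of $P$ as $a=(a_1,\dots,a_K)$. The $K$-fold left/right Cayley complex of $(G,A)$ consists of the following.
\begin{itemize}
\item The vertices are $V=[K]\times[K]\times G$.
\item A left edge is a triple $(a,j,h)\in P\times[K]\times G$. Its $K$ vertices are $(i,j,a_ih)$, $i\in[K]$.
\item A right edge is a triple $(i,h,b)\in[K]\times G\times P$. Its $K$ vertices are $(i,j,hb_j)$, $j\in[K]$.
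\item The cells are $S=P\times G\times P$. The $(i,j)$ corner of the cell $(a,g,b)$ is the vertex $(i,j,a_igb_j)$. The edges of this cell are the left edges $(a,j,gb_j)$, $j\in[K]$, and the right edges $(i,a_ig,b)$, $i\in[K]$.
\end{itemize}
\end{dfn}

For $K=2$ this is a four-partite form of the complex in \cite{DELLM2}. The cells and edges through a vertex $v=(i,j,h)$ are
\[
c_v(a,b)=(a,\,a_i^{-1}hb_j^{-1},\,b),\qquad e_v(a)=(a,j,a_i^{-1}h),\qquad e'_v(b)=(i,hb_j^{-1},b)\qquad(a,b\in P).
\]
The cell $c_v(a,b)$ contains $e_v(a)$ and $e'_v(b)$. Its other edges are
\begin{equation}\label{eq:other}
\begin{aligned}
&e_{v'}(a), &&\text{where } v'=(i,j',hb_j^{-1}b_{j'}) \text{ and } j'\ne j,\\
&e'_{v''}(b), &&\text{where } v''=(i',j,a_{i'}a_i^{-1}h) \text{ and } i'\ne i.
\end{aligned}
\end{equation}
Accordingly, for $\varphi:V\to\mathbb R$ we define
\begin{equation}\label{eq:M}
M\varphi(i,j,h)=\sum_{i'\ne i}\E_{a\in P}\,\varphi(i',j,a_{i'}a_i^{-1}h)+\sum_{j'\ne j}\E_{b\in P}\,\varphi(i,j',hb_j^{-1}b_{j'}).
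\end{equation}
The next statement is a variant of the Alon--Chung lemma \cite{AC}. It will give both distance and testability.

\begin{pro}\label{pro:support}
Let $\sigma>0$ and $\mu=\sigma/(4K)$, and let $(G,A)$ be a $\lambda$-expander with $\lambda^2\le\mu$. If $\varphi:V\to\mathbb R_{\ge0}$ is non-zero and $\sigma\varphi\le M\varphi$ at every vertex, then $|\supp\varphi|\ge\mu|G|$.
\end{pro}

\begin{proof}
Put $\Phi(h)=\sum_{i,j}\varphi(i,j,h)$. Two distinct entries of a uniform element of $P$ are independent and uniform in $A$. Hence summing the hypothesis over $i,j$ gives $\sigma\Phi\le K(T_L^2\Phi+T_R^2\Phi)$. Let $\beta$ be the density of $\supp\Phi$ in $G$, so that $(\E\Phi)^2\le\beta\|\Phi\|^2$ by Cauchy--Schwarz. Taking the inner product with $\Phi$,
\[
\sigma\|\Phi\|^2\le K\big(\|T_L\Phi\|^2+\|T_R\Phi\|^2\big)\le2K\big((\E\Phi)^2+\lambda^2\|\Phi\|^2\big)\le2K(\beta+\lambda^2)\|\Phi\|^2.
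\]
Thus $\beta\ge2\mu-\lambda^2\ge\mu$.
\end{proof}

We shall also need to shuffle the cells.

\begin{lem}\label{lem:sampler}
Let $(G,A)$ be a $\lambda$-expander, $\nu\ge1$ and $D=r^2|A|^\nu$. There are explicit permutations $\pi_1,\dots,\pi_D$ of $S$ with the following property. If $\epsilon>0$ and $Q\subset S$ has density $\beta$, then all but a $\lambda^{2\nu}/\epsilon^2$ fraction of the cells $c$ satisfy
\begin{equation}\label{eq:typical}
|\{d\in[D]:\pi_d(c)\in Q\}|\le(\beta+\epsilon)D.
\end{equation}
\end{lem}

\begin{proof}
Identify $S$ with $G\times\mathbb Z/r^2\mathbb Z$. Take the maps $(g,z)\mapsto(g_1\cdots g_\nu g,\,z+z')$, indexed by $g_1,\dots,g_\nu\in A$ and $z'\in\mathbb Z/r^2\mathbb Z$. The left side of \eqref{eq:typical} at $(g,z)$ is $D\cdot T_L^\nu\Phi(g)$, where $\Phi(g)=\E_z1_Q(g,z)$. Since $\|T_L^\nu\Phi-\beta\|\le\lambda^\nu$, Chebyshev's inequality applies.
\end{proof}

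The following theorem supplies explicit infinite families of $\lambda$-expanders, with $|A|$ fixed, for every $\lambda>0$.

\begin{thm}[\cite{LPS}]\label{thm:LPS}
Let $p\equiv1\pmod4$ and $p'\equiv1\pmod{4p}$ be primes. There is an explicit symmetric subset $A$ of $G=PSL_2(\F_{p'})$, of size $p+1$, such that $(G,A)$ is a $\frac{2\sqrt p}{p+1}$-expander.
\end{thm}

\section{Codes}\label{sec:codes}

We begin with the base code. Its coordinates form a set $E=P\times[N]$, and we call the first component of a coordinate its colour. A matrix in $\F^{E\times E}$ is divided into $N\times N$ blocks, indexed by pairs of colours $(a,b)$, and hence into $r$ block rows and $r$ block columns. For $K\ge2$ set
\begin{equation}\label{eq:constants}
\gamma=\frac1{8K},\qquad\sigma=\frac{\gamma^3}{72},\qquad\mu=\frac{\sigma}{4K}.
\end{equation}
It is essential that these constants do not depend on $r$.

\begin{pro}\label{pro:base}
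For every $K\ge2$ and every set $P$ of $r$ colours there are $N$ and a code $C_1\le\F^E$, $E=P\times[N]$, with the following properties.
\begin{enumerate}
\item[(i)] $C_1$ is defined by $|E|/K$ equations, and each coordinate appears in at most two of them.
\item[(ii)] The support of every non-zero codeword has more than $\gamma r$ colours.
\item[(iii)] Let $f,f'\in\F^{E\times E}$, where the columns of $f$ and the rows of $f'$ lie in $C_1$. Let $\Omega$ be the set of blocks in which they differ. Then there is $w\in C_1\otimes C_1$ such that
\[
\#\{\text{block columns where }f\ne w\}+\#\{\text{block rows where }f'\ne w\}\le\frac{|\Omega|}{\sigma r}.
\]
\end{enumerate}
\end{pro}

We prove this at the end of the section. From now on $(G,A)$ is a $\lambda$-expander with $\lambda^2\le\mu$, the colours are $P=A^K$, and $C_1$ is as above. Put $C_0=C_1\otimes C_1$ and $m=|E|^2$.

\begin{dfn}\label{dfn:outer}
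Consider words $x$ which assign an $N\times N$ matrix $x_{ij}(c)$ over $\F$ to each cell $c$ and each $(i,j)\in[K]^2$. The view of $x$ at $v=(i,j,h)$ is the matrix $x_v\in\F^{E\times E}$ whose $(a,b)$ block is $x_{ij}(c_v(a,b))$. The outer code $L=L[G,A,C_1]$ is the scalar code defined by two kinds of equations.
\begin{itemize}
\item[(V)] For each vertex $v$, every row and column of $x_v$ satisfies the equations of $C_1$. Equivalently, $x_v\in C_0$.
\item[(S)] For each cell $c$, $\sum_ix_{ij}(c)=0$ for all $j$, and $\sum_jx_{ij}(c)=0$ for all $i$.
\end{itemize}
\end{dfn}

The views partition the coordinates of $L$. We may therefore index the coordinates by pairs $(v,z)\in V\times[m]$, and we write $\cell(v,z)$ for the cell to which $(v,z)$ belongs. Every cell has $K^2N^2$ coordinates.

\begin{pro}\label{pro:outer}
The code $L$ has length $n=K^2m|G|$. It has $2n/K$ equations of each kind, so its rate is at least $1-4/K$. Each coordinate appears in at most six equations. Every non-zero codeword has a non-zero view at $\mu|G|$ or more vertices.
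\end{pro}

\begin{proof}
A vertex has $2m/K$ equations (V) on its $m$ coordinates, and a cell has $2KN^2$ equations (S) on its $K^2N^2$ coordinates. A coordinate appears in at most four of the former and in two of the latter.

Let $0\ne x\in L$, and let $\varphi$ be the indicator of the vertices with a non-zero view. Suppose that $\varphi(v)=1$, where $v=(i,j,h)$. Some column of $x_v$ is a non-zero word of $C_1$, so more than $\gamma r$ block rows $a$ are non-zero. For each such $a$ there is a cell $c=c_v(a,b)$ with $x_{ij}(c)\ne0$. By (S), $x_{i'j}(c)\ne0$ for some $i'\ne i$, and hence $\varphi(i',j,a_{i'}a_i^{-1}h)=1$. This shows that $M\varphi\ge\gamma\varphi\ge\sigma\varphi$, and Proposition \ref{pro:support} applies.
\end{proof}

Next comes the inner code. It has constant length and need not be testable. We obtain it from the classical relation between matchings and generic matrices \cite{Edm}.

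\begin{pro}\label{pro:inner}
Let $q\ge2$, $0<\delta<1$ and $\rho<\rho_q(\delta)$. For every sufficiently large $\ell$ there are $s_0$ and a code $B\le(\F^{s_0})^\ell$, defined by at most $(1-\rho)s_0\ell$ equations of weight at most $q$, whose non-zero codewords have weight greater than $\delta\ell$.
\end{pro}

\begin{proof}
Put $\alpha=(1-(1-\delta)^q)/\delta$ and $s_1=\lfloor\alpha\ell^{q-1}\rfloor$. Form a matrix with rows indexed by $[\ell]^q$ and with $s_1$ columns for each position $k\in[\ell]$. An entry is a new indeterminate if the position of its column occurs in the tuple of its row, and is zero otherwise.

Let $Q\subset[\ell]$ have size $\beta\ell$ with $\beta\le\delta$. By concavity, the number of tuples meeting $Q$ is
\[
\ell^q\big(1-(1-\beta)^q\big)\ge\alpha\beta\ell^q\ge s_1|Q|.
\]
The same holds for all subsets of $Q$. By Hall's theorem, the columns belonging to $Q$ can be matched to distinct rows along non-zero entries. Hence some maximal minor of these columns is a non-zero polynomial. Multiply these minors over all such $Q$, and choose a point where the product does not vanish, in an extension of $\F$ of some finite degree $e$. The kernel of the resulting matrix has no non-zero word of weight at most $\delta\ell$.

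Over $\F$ this is a code with $s_0=es_1$, defined by $e\ell^q$ equations of weight at most $q$. Finally, $e\ell^q/(s_0\ell)\to1/\alpha=1-\rho_q(\delta)$ as $\ell\to\infty$.
\end{proof}

We now combine the two codes. Let $\pi_1,\dots,\pi_D$ be the permutations of Lemma \ref{lem:sampler}. Let $B$ be the code of Proposition \ref{pro:inner} with parameters $\rho',\delta'$ and length $\ell=tD$, where $t\ge1/\delta'$. Identify its positions with $[t]\times[D]$. A scalar coordinate $\iota$ of $B$ thus belongs to a position $(\tau(\iota),d(\iota))$, and we call $\tau(\iota)$ its class. Fix an information set $\Lambda$, that is, a set of scalar coordinates such that the restriction $B\to\F^\Lambda$ is bijective.

\begin{dfn}\label{dfn:folded}
A word $X$ consists of field elements $X_\iota(v,\omega)$, where $\iota$ is a scalar coordinate of $B$, $v\in V$ and $\omega=(\omega_1,\dots,\omega_t)\in[m]^t$. The folded code $C[L,B]$ is defined by the following equations.
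\begin{itemize}
\item[(F1)] For each $(v,\omega)$, the vector $X(v,\omega)=(X_\iota(v,\omega))_\iota$ satisfies the equations of $B$.
\item[(F2)] For each $\iota$, each $v$ and each direction $\tau\ne\tau(\iota)$, every line in direction $\tau$ of the array $X_\iota(v,\cdot)$ satisfies the $2m/K$ equations of $C_0$ given in (V).
\item[(F3)] For each $\iota\in\Lambda$ and each fixed value of $(\omega_\tau)_{\tau\ne\tau(\iota)}$, the word $(v,\omega_{\tau(\iota)})\mapsto X_\iota(v,\omega)$ satisfies (S). We call these words the slices of $X_\iota$.
\end{itemize}
The symbols of the code are indexed by $[t]\times S$. The element $X_\iota(v,\omega)$ is stored in the symbol
\begin{equation}\label{eq:store}
\Big(\tau(\iota),\ \pi_{d(\iota)}\big(\cell(v,\omega_{\tau(\iota)})\big)\Big).
\end{equation}
\end{dfn}

Each symbol stores $s=Ds_0K^2N^2m^{t-1}$ field elements, a number independent of $|G|$. The equations (F2) leave out one direction for each $\iota$. The key point is that (F1) makes up for this.

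\begin{lem}\label{lem:force}
The equations (F1) and (F2) hold at a vertex $v$ if and only if $X(v,\cdot)\in B\otimes C_0^{\otimes t}$.
\end{lem}

\begin{proof}
The `if' part is clear. Conversely, take a line $\omega^1,\dots,\omega^m$ in direction $\tau$, and an equation of $C_0$ with coefficients $\psi_1,\dots,\psi_m$. By (F1), the vector $\sum_z\psi_zX(v,\omega^z)$ lies in $B$. By (F2), it vanishes on all coordinates outside class $\tau$. So its weight is at most $D\le\delta'\ell$, and it is zero. Hence every $X_\iota(v,\cdot)$ satisfies the equations of $C_0$ in all $t$ directions.
\end{proof}

\begin{pro}\label{pro:folded}
All equations of $C=C[L,B]$ have weight at most $q$, and $\rho(C)\ge\rho'-2t/K$. Moreover, $\delta(C)\ge\delta'-\epsilon$ whenever $\epsilon>0$ satisfies
\begin{equation}\label{eq:nu}
\frac{t\lambda^{2\nu}}{\epsilon^2}<\frac{\mu}{K^2m^t}.
\end{equation}
\end{pro}

\begin{proof}
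An equation (F1) involves at most $q$ positions of $B$ at one pair $(v,\omega)$, and hence at most $q$ symbols. In an equation (F2) or (F3), both $\iota$ and $\cell(v,\omega_{\tau(\iota)})$ are fixed, so it involves one symbol. Divided by the total number of scalar coordinates, the numbers of equations of the three kinds are at most $1-\rho'$, $2(t-1)/K$ and $2/K$. This gives the rate.

Let $0\ne X\in C$. Then $X_\iota\ne0$ for some $\iota\in\Lambda$. By Lemma \ref{lem:force} and (F3), the slices of $X_\iota$ are codewords of $L$. By Proposition \ref{pro:outer}, $X(v,\cdot)\ne0$ for at least $\mu|G|$ of the $K^2|G|$ vertices. Therefore $X(v,\omega)\ne0$ for at least a $\mu/(K^2m^t)$ fraction of all pairs $(v,\omega)$.

Let $Q_\tau$ be the set of cells $c$ for which the symbol $(\tau,c)$ of $X$ is non-zero, and let $\beta_\tau$ be its density. For a uniform pair $(v,\omega)$, each $\cell(v,\omega_\tau)$ is uniform in $S$. By Lemma \ref{lem:sampler} and \eqref{eq:nu}, there is a pair with $X(v,\omega)\ne0$ such that, for every $\tau$, the cell $\cell(v,\omega_\tau)$ satisfies \eqref{eq:typical} with respect to $Q_\tau$. If $X(v,\omega)$ is non-zero at position $(\tau,d)$, then $\pi_d(\cell(v,\omega_\tau))\in Q_\tau$ by \eqref{eq:store}. Thus
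\[
\delta'tD<\wt(X(v,\omega))\le\sum_\tau(\beta_\tau+\epsilon)D.
\]
The fraction of non-zero symbols of $X$ is $\frac1t\sum_\tau\beta_\tau$, which therefore exceeds $\delta'-\epsilon$.
\end{proof}

It remains to construct the base code. We use a directed multigraph, and speak of its nodes and arcs to distinguish it from the complex. Cycles and degrees ignore directions. Loops and pairs of parallel arcs count as cycles.

\begin{lem}\label{lem:graph}
Let $N=K2^r$. There is a directed multigraph $Y$ with arc set $E=P\times[N]$ and $|E|/K$ nodes, in which every cycle has more than $\gamma r$ colours.
\end{lem}

\begin{proof}
Take $n_0=r2^r=|E|/K$ nodes. For each colour draw $2N$ arcs, with all endpoints independent and uniform. A set of at most $\gamma r$ colours carries at most $2N\gamma r=n_0/4$ arcs. The expected number of cycles of length $k$ among these arcs is at most $(n_0/4)^k\,2^k\,n_0^{-k}=2^{-k}$. Summing over $k\ge1$ and over the sets of colours, the expected number of cycles with at most $\gamma r$ colours is at most $2^r\le N$. Fix an outcome with at most $N$ such cycles, and delete one arc from each. Every colour retains at least $N$ arcs, and we keep exactly $N$ of them.
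\end{proof}

Let $\partial$ be the boundary map of $Y$, which sends an arc to its head minus its tail, and let $C_1=\ker\partial\le\F^E$. Property (i) is immediate. The support of a non-zero codeword has no node of degree one, so it contains a cycle. This gives (ii). The next lemma is the main step towards (iii). Put $\theta=\gamma^2/18$, so that $\sigma=\theta\gamma/4$.

\begin{lem}\label{lem:forest}
Let $f,f'$ be as in Proposition \ref{pro:base}(iii), and let $I,J\subset P$ have size at most $\gamma r/2$. Let $x$ be the matrix obtained from $f-f'$ by deleting the block rows in $I$ and the block columns in $J$. If every block row and block column of $x$ has at most $\theta r$ non-zero blocks, then $x=0$.
\end{lem}

\begin{proof}
Contract all arcs of $Y$ with colours in $I$. Call the resulting multigraph $Y'$, and its boundary map $\partial'$. The arcs of $Y'$ index the rows of $x$. A cycle of $Y'$ can be completed to a cycle of $Y$ using contracted arcs, so it has more than $\gamma r/2$ colours.

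Let $y=\partial'x$, with $\partial'$ applied to each column. The columns of $f$ lie in $C_1$, so their restrictions are killed by $\partial'$. Hence, for each node $u$ of $Y'$, the row $y(u,\cdot)$ is a linear combination of restricted rows of $f'$. It is thus a word of $C_1$ restricted to the colours outside $J$. Let $U$ be the set of nodes with $y(u,\cdot)\ne0$. By (ii), for $u\in U$ the support of $y(u,\cdot)$ has more than $\gamma r/2$ colours.

For $b\in P$, let $F_b$ be the set of arcs $\alpha$ such that $x(\alpha,\beta)\ne0$ for some column $\beta$ of colour $b$. In particular $F_b$ is empty for $b\in J$. By hypothesis, each $F_b$ has at most $\theta r$ colours, and each arc lies in at most $\theta r$ of the sets $F_b$.

Put $k=9/\gamma=72K$. Choose $b^1,\dots,b^k\in P$ independently and uniformly, and let $F=F_{b^1}\cup\dots\cup F_{b^k}$. This set has at most $k\theta r=\gamma r/2$ colours, so it is always a forest. A node $u\notin U$ is never a leaf of $F$. Indeed, if $\alpha$ meets $u$ and $x(\alpha,\beta)\ne0$, then $y(u,\beta)=0$ forces a second arc at $u$ in the support of column $\beta$.

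If $U$ is empty, then $F$ is a forest without leaves, so it is empty for every choice of the $b^i$. Hence $x=0$, as required.

Suppose that $U$ is not empty. In a forest, the sum of $\deg-2$ over the non-isolated nodes is at most zero. The non-isolated nodes outside $U$ contribute non-negative terms, and therefore
\begin{equation}\label{eq:forest}
\sum_{u\in U}\deg_F(u)\le2|U|.
\end{equation}
Now fix $u\in U$. For each colour $b$ in the support of $y(u,\cdot)$, choose an arc $\alpha(b)\in F_b$ at $u$. Call $i\in[k]$ successful if $b^i$ is such a colour and $\alpha(b^i)\notin F_{b^j}$ for all $j\ne i$. Each $i$ is successful with probability at least $\frac\gamma2(1-k\theta)\ge\frac\gamma4$. Distinct successful indices give distinct arcs of $F$ at $u$. Thus $\E\deg_F(u)\ge k\gamma/4=9/4$ for every $u\in U$, which contradicts \eqref{eq:forest}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:base}]
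Only (iii) is left. If $|\Omega|\ge2\sigma r^2$, then $w=0$ will do. So assume that $|\Omega|<2\sigma r^2=\theta\gamma r^2/2$.

Start with $I=J=\emptyset$. As long as some block row outside $I$ has more than $\theta r$ blocks of $\Omega$ outside the block columns $J$, add it to $I$. Likewise add block columns to $J$, and continue until neither step is possible. Each step covers more than $\theta r$ new blocks of $\Omega$, so
\[
|I|+|J|\le\frac{|\Omega|}{\theta r}\le\frac{\gamma r}2.
\]
By Lemma \ref{lem:forest}, $f$ and $f'$ agree outside the block rows $I$ and the block columns $J$. The columns and rows of this common submatrix lie in the corresponding restrictions of $C_1$. So it lies in the tensor product of these restrictions, and is the restriction of some $w\in C_1\otimes C_1$.

A column of $f-w$ with colour outside $J$ is a word of $C_1$ supported on the colours $I$, so it vanishes by (ii). Similarly, the rows of $f'-w$ with colours outside $I$ vanish. The quantity in (iii) is therefore at most $|I|+|J|\le|\Omega|/(\sigma r)$.
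\end{proof}

\section{Proofs}\label{sec:proofs}

We now state the results in full. The field $\F$ is fixed throughout.

\begin{thm}\label{thm:main}
Let $0<\delta<1$.
\begin{enumerate}
\item[(a)] If $q\ge2$ and $\rho<\rho_q(\delta)$, there are $s\in\mathbb N$, $\kappa>0$ and an explicit family of linear codes over $\F^s$, of lengths tending to infinity, each with rate at least $\rho$, normalized distance at least $\delta$ and a $(q,\kappa)$-tester.
\item[(b)] Let $q\ge1$. Suppose that there are linear codes of arbitrarily large length, with rate at least $\rho$ and normalized distance at least $\delta$, each having a $(q,\kappa)$-tester for some $\kappa>0$. Then $\rho\le\rho_q(\delta)$. Here the testers may be adaptive, and $\kappa$ and the alphabet may vary with the code.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:scalar}
If $q\ge3$ and $\rho<\frac{q-2}{q+4}$, there are $\delta,\kappa>0$ and an explicit family of scalar codes over $\F$, of lengths tending to infinity, each with rate at least $\rho$, normalized distance at least $\delta$ and a $(q,\kappa)$-tester.
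\end{thm}

Let us first deduce the corollary.

\begin{proof}[Proof of Corollary \ref{cor:intro}]
The inequality $\rho<\rho_q(\delta)$ is equivalent to $(1-\delta)^q<\epsilon/(1-\rho)$, that is, to $q>q_0$. In the same way, $\rho>\rho_q(\delta)$ is equivalent to $q<q_0$. Since $q_0>1$, Theorem \ref{thm:main} covers both cases.
\end{proof}

In what follows only the group $G$ grows, while $K$, $|A|$, $C_1$, $t$, $D$ and $B$ are fixed. Constants implied by $O(\cdot)$ may depend on these fixed data, but not on $G$. All our codes have length proportional to $|G|$ and $O(|G|)$ equations. Each equation involves $O(1)$ scalar coordinates, and each scalar coordinate appears in $O(1)$ equations.

\begin{dfn}\label{dfn:tester}
The tester picks one of the defining equations uniformly at random, and accepts if it holds. We call the equations \emph{sound} if every word which violates $\Delta$ of them can be turned into a codeword by changing $O(\Delta)$ scalar coordinates.
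\end{dfn}

If the equations are sound and have weight at most $q$, then this is a $(q,\kappa)$-tester, with $\kappa>0$ independent of $G$.

\begin{thm}\label{thm:sound}
The equations (V) and (S) of the outer code $L$ are sound.
\end{thm}

Suppose that a word $x$ satisfies (V). To a left edge $e=(a,j,h)$ we attach the $N\times|E|$ matrix $y_e$ obtained by summing block row $a$ of $x_v$ over the $K$ vertices $v$ of $e$. Its rows lie in $C_1$. Its $b$-th block is $\sum_ix_{ij}(c)$, where $c=(a,hb_j^{-1},b)$. Similarly, to a right edge $e=(i,h,b)$ we attach the sum $y_e$ of block column $b$ of the views at its vertices. The columns of this matrix lie in $C_1$. Its $a$-th block is $\sum_jx_{ij}(c)$, where $c=(a,a_i^{-1}h,b)$.

Let $R(x)$ be the set of edges with $y_e\ne0$. The entries of the matrices $y_e$ are exactly the left sides of the equations (S). So $|R(x)|$ is at most the number of violated equations, and $R(x)$ is empty if and only if $x\in L$.

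\begin{alg}\label{alg}
The input is a word $x$ satisfying (V). While there are $v\in V$ and $w\in C_0$ such that replacing $x_v$ by $x_v-w$ decreases $|R(x)|$, make this replacement. Then output $x$.
\end{alg}

Each step preserves (V), and the number of steps is at most the initial size of $R(x)$.

\begin{pro}\label{pro:stuck}
If $x$ is the output of Algorithm \ref{alg}, then either $x\in L$ or $|R(x)|\ge\mu|G|/K$.
\end{pro}

\begin{proof}
Let $\varphi(v)$ be the number of edges of $R=R(x)$ through $v$. Fix $v=(i,j,h)$. Let $f'$ be the matrix whose block row $a$ is $y_{e_v(a)}$, and let $f$ be the matrix whose block column $b$ is $y_{e'_v(b)}$. The rows of $f'$ and the columns of $f$ lie in $C_1$. Let $\Omega$ be the set of blocks where they differ.

Replacing $x_v$ by $x_v-w$ turns $f$ and $f'$ into $f-w$ and $f'-w$. It does not affect the edges which avoid $v$. Take $w$ from Proposition \ref{pro:base}(iii). After the replacement, at most $|\Omega|/(\sigma r)$ edges through $v$ would lie in $R$. Since the algorithm has stopped,
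\begin{equation}\label{eq:minimal}
\varphi(v)\le\frac{|\Omega|}{\sigma r}.
\end{equation}

Let $c=c_v(a,b)$. The $(a,b)$ blocks of $f'$ and $f$ are $\sum_{i'}x_{i'j}(c)$ and $\sum_{j'}x_{ij'}(c)$. If none of the other edges of $c$ lies in $R$, then both are equal to $\sum_{i',j'}x_{i'j'}(c)$. So for every $(a,b)\in\Omega$, one of the edges in \eqref{eq:other} lies in $R$.

For fixed $b$ and $j'$, the vertex $v'$ in \eqref{eq:other} does not depend on $a$, and at most $\varphi(v')$ values of $a$ have $e_{v'}(a)\in R$. The same holds for $v''$, with the roles of $a$ and $b$ exchanged. Comparing with \eqref{eq:M}, we get $|\Omega|\le r\cdot M\varphi(v)$. Together with \eqref{eq:minimal}, this gives $\sigma\varphi\le M\varphi$.

If $R$ is not empty, Proposition \ref{pro:support} shows that its edges cover at least $\mu|G|$ vertices. Each edge has $K$ vertices, and the claim follows.
\end{proof}

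\begin{proof}[Proof of Theorem \ref{thm:sound}]
Let $x$ violate $\Delta$ equations. Replace by zero each view which violates (V). This changes $O(\Delta)$ coordinates, and gives a word satisfying (V) with $|R|=O(\Delta)$. Run Algorithm \ref{alg}, which changes $O(\Delta)$ more coordinates. If the output is in $L$, we are done. Otherwise Proposition \ref{pro:stuck} gives $|G|=O(\Delta)$, and we can afford to replace the whole word by zero.
\end{proof}

Soundness passes from the outer code to the folded code.

\begin{pro}\label{pro:folded-sound}
The equations (F1), (F2) and (F3) of $C[L,B]$ are sound.
\end{pro}

\begin{proof}
Let $X$ violate $\Delta$ equations. Set $X(v,\cdot)=0$ at every vertex where (F1) or (F2) fails. This changes $O(\Delta)$ coordinates, and the new word violates $O(\Delta)$ equations, all of type (F3). By Lemma \ref{lem:force}, we now have $X(v,\cdot)\in B\otimes C_0^{\otimes t}$ for all $v$.

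Choose an information set $\Theta\subset[m]^{t-1}$ for $C_0^{\otimes(t-1)}$, and let $(\xi_\eta)_{\eta\in\Theta}$ be the basis of this code which restricts to the standard basis on $\Theta$. Fix $\iota\in\Lambda$, and put $\tau=\tau(\iota)$. Write $\omega'$ for $\omega$ without its $\tau$-th entry. Then
\begin{equation}\label{eq:expand}
X_\iota(v,\omega)=\sum_{\eta\in\Theta}x^\eta(v,\omega_\tau)\,\xi_\eta(\omega'),
\end{equation}
where $x^\eta$ is the slice of $X_\iota$ at $\omega'=\eta$. Each $x^\eta$ satisfies (V) and violates $O(\Delta)$ of the equations (S). By Theorem \ref{thm:sound}, it differs in $O(\Delta)$ coordinates from a codeword of $L$. Substitute these codewords into \eqref{eq:expand}. We obtain an array $\tilde X_\iota$ which differs from $X_\iota$ in $O(\Delta)$ entries, satisfies (F3), and has $\tilde X_\iota(v,\cdot)\in C_0^{\otimes t}$ for all $v$.

Do this for every $\iota\in\Lambda$. Then, at each $(v,\omega)$, extend $(\tilde X_\iota(v,\omega))_{\iota\in\Lambda}$ to the unique codeword $\tilde X(v,\omega)$ of $B$. The extension is linear and does not depend on $(v,\omega)$, so $\tilde X(v,\cdot)\in B\otimes C_0^{\otimes t}$. Thus $\tilde X$ is a codeword. Finally, $\tilde X(v,\omega)=X(v,\omega)$ unless a coordinate in $\Lambda$ was changed at $(v,\omega)$. So the two words differ in $O(\Delta)$ coordinates.
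\end{proof}

We can now complete the proofs of the main theorems.

\begin{proof}[Proof of Theorem \ref{thm:main}]
(a) By continuity, there is $\epsilon>0$ such that $\delta'=\delta+\epsilon<1$ and $\rho'=\rho+\epsilon<\rho_q(\delta')$. Choose the remaining parameters in the following order.
\begin{enumerate}
\item Put $t=\lceil1/\delta'\rceil$ and $K=\lceil2t/\epsilon\rceil$. This determines $\mu$ by \eqref{eq:constants}.
\item Take a prime $p\equiv1\pmod4$ such that $\lambda=2\sqrt p/(p+1)$ satisfies $\lambda^2\le\mu$. This determines $r=(p+1)^K$. Take $C_1$ from Proposition \ref{pro:base}, which determines $m$.
\item Take $\nu$ so large that \eqref{eq:nu} holds, and that Proposition \ref{pro:inner} applies to $\rho',\delta'$ with $\ell=tD$, where $D=r^2(p+1)^\nu$. Take $B$ from that proposition.
\end{enumerate}
The codes $C_1$ and $B$ have constant size and can be found by exhaustive search.

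Now let $(G,A)$ run over the expanders of Theorem \ref{thm:LPS} for this $p$. There are infinitely many, by Dirichlet's theorem. The codes $C[L[G,A,C_1],B]$ are explicit and have a fixed alphabet. By Proposition \ref{pro:folded}, they have rate at least $\rho$, normalized distance at least $\delta$, and equations of weight at most $q$. By Proposition \ref{pro:folded-sound}, they form a $q$-query LTC.

(b) This is Gallager's argument, which we include for completeness. Let $C\le(\F^s)^n$ be one of the codes. Suppose that $f$ satisfies every equation of weight at most $q$ which holds on $C$. Then on any $q$ positions $f$ agrees with some codeword. Every run of the tester on $f$ is therefore also a run on a codeword, and it accepts. Since $\kappa>0$, it follows that $f\in C$. Hence $C$ is defined by $(1-\rho(C))sn$ independent equations of weight at most $q$.

Let $Q$ be a set of $u<\delta(C)n$ positions. No non-zero codeword is supported on $Q$, so at least $su$ of these equations involve a position in $Q$. Averaging over all such $Q$ gives
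\begin{equation}\label{eq:converse}
(1-\rho(C))\left(1-\binom{n-q}{u}\Big/\binom nu\right)\ge\frac un.
\end{equation}
Take $u=\lceil\delta n\rceil-1$ and let $n\to\infty$. We obtain $(1-\rho)(1-(1-\delta)^q)\ge\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scalar}]
Choose $K>4$ with $(1-4/K)\frac{q-2}{q+4}\ge\rho$. Choose $p$ and $C_1$ as in step 2 above, and let $L$ be the outer code, of length $n$.

Consider an equation of $L$ with $k\ge1$ terms. Divide the terms into $k'=\lceil k/(q-2)\rceil$ groups of size at most $q-2$, with sums $z_1,\dots,z_{k'}$. Introduce new coordinates $u_1,\dots,u_{k'-1}$, put $u_0=u_{k'}=0$, and replace the equation by the chain
\[
u_i=u_{i-1}+z_i\qquad(1\le i\le k').
\]
These equations have weight at most $q$. Doing this for every equation of $L$ defines a code $L'$ which projects bijectively onto $L$.

The chain uses at most $k/(q-2)$ new coordinates, and by Proposition \ref{pro:outer} the numbers $k$ sum to at most $6n$. So $L'$ has length at most $n+6n/(q-2)=n\frac{q+4}{q-2}$, and its rate is at least $\rho$. Its non-zero codewords have weight at least $\mu|G|$, which is a constant fraction of the length.

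Suppose that a word $(x,u)$ violates $\Delta$ of the new equations. Summing along chains shows that $x$ violates at most $\Delta$ equations of $L$. By Theorem \ref{thm:sound}, it differs in $O(\Delta)$ coordinates from some $\tilde x\in L$. Let $(\tilde x,\tilde u)\in L'$ be the corresponding codeword. Then $u$ and $\tilde u$ agree on each chain which has no violated equation and no changed coordinate of $x$. There are $O(\Delta)$ other chains, each of length $O(1)$. Hence the equations of $L'$ are sound.
\end{proof}

\begin{rem}\label{rem:lower}
For rate $1-\epsilon$, Theorem \ref{thm:scalar} applies with $q=\lfloor6/\epsilon\rfloor-3$. On the other hand, \eqref{eq:converse} with $u=1$ shows that every good linear $q$-query LTC has rate at most $1-1/q$. For binary codes this bound does not need linearity. Such a code is the set of solutions of a $q$-CNF formula, and no two solutions differ in a single bit. By \cite{PPZ}, a $q$-CNF formula in $n$ variables has at most $2^{n-n/q}$ such isolated solutions.
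\end{rem}

\section{Small alphabets: suggestions for further research}

Let $\rho^*(q)$ be the supremum of the rates of good binary linear $q$-query LTCs. For $q\ge3$ we have shown that
\[
\frac{q-2}{q+4}\le\rho^*(q)\le1-\frac1q.
\]
The proof of Theorem \ref{thm:scalar} gives the lower bound $(q-2)/(q-2+c)$ from any good codes of rate tending to $1$, defined by sound equations of bounded weight, in which each coordinate appears at most $c$ times. Our value $c=6$ comes from three equations in each of the two directions of the complex.

\begin{que}
What is $\rho^*(q)$? Can $c$ be taken smaller than $6$? More generally, does local testability cost any rate over a fixed alphabet, compared with good LDPC codes whose equations have the same weight?
\end{que}

Theorem \ref{thm:main} says that for linear codes this cost tends to zero as the alphabet grows. Our proof gives very slow convergence, since $N$ is exponential in $r$ and $r$ is exponential in $K$. It also gives a very small $\kappa$.

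\begin{que}
Fix $q$ and $\delta$. Can the rate $\rho_q(\delta)-\epsilon$ be attained with $s$ and $1/\kappa$ polynomial in $1/\epsilon$?
\end{que}

\end{document}
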